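# Classifying Hilbert Manifolds up to Bi-Lipschitz Equivalence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hilbert manifolds of the same homotopy type are homeomorphic. We prove the Lipschitz counterpart of this theorem. Between complete metric spaces with finite uniform atlases of bi-Lipschitz charts in separable Hilbert space, every Lipschitz homotopy equivalence is Lipschitz homotopic to a bi-Lipschitz homeomorphism. No smoothness is assumed. It follows that every Lipschitz contractible such manifold is bi-Lipschitz equivalent to the Hilbert ball, and that the products of closed smooth manifolds with this ball are classified by homotopy type.

**Keywords.** Hilbert manifolds, bi-Lipschitz equivalence, Lipschitz homotopy, parallel transport, collars, unknotting, infinite sums.

## 1 Introduction

This paper carries the classification of Hilbert manifolds from the topological to the Lipschitz category. Our tool is a way to split a sphere of any radius off Hilbert space, with distortion independent of the radius.

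**Motivation.** Many distinctions between manifolds disappear in infinite dimensions. Klee showed that the closed unit ball of Hilbert space is homeomorphic to its boundary [Kle53]. By 1970, work of Burghelea and Kuiper, Eells and Elworthy, Henderson, and others had turned this example into a classification: separable Hilbert manifolds are determined by their homotopy type [BuKu69, EeEl70, Hen70]. The constructions give no control of distances. For example, they delete points from Hilbert space, which completeness forbids for bi-Lipschitz maps. How much of the theory survives with bounded distortion is a long-standing question in nonlinear functional analysis; see [BeLi00] and the introduction of [Ive10].

Progress has concentrated on Klee's example. Nowak, and Benyamini and Sternfeld, showed that the sphere is Lipschitz contractible [Now79, BeSt83]. Nahum and Ives related the bi-Lipschitz equivalence of ball and sphere to the homogeneity of the ball and to the equivalence of a half-space with the whole space [Nah, Ive10]. Very recently, an equivalence of ball and sphere was constructed for $c_0$ and $\ell_p$, $p\ne2$, in [Seq26], which also reports one for Hilbert space proposed by Hamad. We know of no earlier bi-Lipschitz classification for a general class of Hilbert manifolds.

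**Results.** We solve the classification problem for manifolds with finitely many, uniformly overlapping charts. The charts may have arbitrary topology, and the transitions need only be Lipschitz. There are three contributions:

1. an absorption theorem that splits off spheres of all radii, with Lipschitz dependence on the radius down to zero;
2. the proof that Lipschitz homotopy type is a complete bi-Lipschitz invariant;
3. applications to contractible manifolds, to open subsets of Hilbert space, and to finite-dimensional manifolds.

The first result implies the equivalence of the Hilbert ball and sphere, for which we claim no priority. We need the sharper statement and prove it from scratch.

**Outline.** Section 2 fixes the category in which we work. Section 3 proves the absorption theorem. Section 4 classifies bounded manifolds. Section 5 removes the assumption of boundedness and draws consequences. Section 6 lists open questions.

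## 2 Background

Throughout, $H$ is the real separable Hilbert space of infinite dimension, $B$ is its closed unit ball, and $S$ is its unit sphere. Products carry the Euclidean combination of the metrics.

**Lipschitz maps.** From now on, *maps* and *homotopies* are Lipschitz. An *equivalence* is a bi-Lipschitz bijection, and $X\cong Y$ means that one exists. An *embedding* is an equivalence onto a subspace. For example, two bounded closed convex sets with a common interior point are equivalent by radial rescaling from that point. This equivalence fixes their common boundary points.

We use two published results. The first is Kirszbraun's theorem; see [BeLi00, Chapter 1].

**Extension Theorem.** *A map from a subset of a Hilbert space to a Hilbert space extends to the whole space with the same Lipschitz constant.*

If the values lie in a closed convex set, nearest point projection keeps the extension in that set.

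**Contraction Theorem [Now79, BeSt83].** *There are a point $e\in S$ and a map $\kappa:S\times[0,1]\to S$ with $\kappa(p,0)=p$ and $\kappa(p,1)=e$.*

**Manifolds.** A subset is *deep* in $W$ if it has positive distance from the complement of $W$. A cover is *uniform* if, for some $\delta>0$, every ball of radius $\delta$ lies in one of its members. A function with bounded image is Lipschitz as soon as it is Lipschitz on each member of a finite uniform cover. We use this whenever we extend a map by zero or by the identity.

**Definition.** A *chart* of a metric space is an embedding of an open subset onto an open subset of $H$. A *manifold* is a non-empty complete metric space with a finite uniform cover by domains of charts.

The sphere is a manifold, by two stereographic projections. A product of two manifolds is a manifold, since $H\times H$ is isometric to $H$.

A chart $\varphi:W\to H$ takes deep subsets of $W$ to deep subsets of $\varphi(W)$. Indeed, suppose $W$ contains the open ball of radius $r$ around $y$ and $\varphi^{-1}$ is $L$-Lipschitz. A segment of length less than $r/L$ that starts at $\varphi(y)$ has no first point outside $\varphi(W)$, because the preimages of the earlier points converge inside that ball. Hence a bounded map with support deep in $W$, read in the chart and extended by zero, is Lipschitz on $H$.

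Let $M$ be a bounded manifold with charts $\varphi_k:W_k\to H$, for $1\le k\le n$. Distance functions give *cutoffs* $\lambda_k:M\to[0,1]$, with supports deep in $W_k$, such that the sets $\{\lambda_k=1\}$ cover $M$. The map $(\lambda_k,\lambda_k\varphi_k)_k$ is an embedding, because we recover $\varphi_k$ by division wherever $\lambda_k\ge1/2$. Thus $M$ embeds in $H$, and every map from a subset of $M$ to a closed ball extends to $M$.

**Gluing.** Suppose $R$ is embedded as a closed subset in bounded spaces $P$ and $Q$. We can make both embeddings isometric by passing to equivalent metrics. For $Q$, scale $d_Q$ so that $d_R\le d_Q$ on $R$, and replace $d_Q(x,y)$ by its minimum with
$$\inf_{r,s\in R}\,[\,d_Q(x,r)+d_R(r,s)+d_Q(s,y)\,].$$
The union $P\cup_RQ$ then carries the metric in which $p\in P$ and $q\in Q$ have distance $\inf_r[d(p,r)+d(r,q)]$. A function on the union is Lipschitz if and only if it is Lipschitz on $P$ and on $Q$. In particular, equivalences of the pieces that agree on $R$ give an equivalence of the unions.

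## 3 Absorbing Spheres

We pass a unit vector through an infinite row of Hilbert spaces, one for each scale. Composing infinitely many equivalences usually makes the distortion infinite. We avoid this by arranging that the vector leaving one space does not depend on the vector that entered it. The scheme is a Lipschitz relative of coordinate switching in infinite products [Won67, AnSc69]. Geometric scales also appear in Hohti's work on the Lipschitz homogeneity of the Hilbert cube [Hoh85].

**Parallel transport.** Let $\mathfrak g$ be the Hilbert space of skew-adjoint Hilbert–Schmidt operators on $H$, and put $U=L^2([0,1],\mathfrak g)$. For $u\in U$, the linear equation $\gamma'=u\gamma$, with $\gamma(0)=I$, has a unique absolutely continuous solution $\gamma_u$. Its values are orthogonal operators. We write $G(u)=\gamma_u(1)$. This is the parallel transport map, studied for compact groups by Terng and Thorbergsson [TeTh95]. Since
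$$(\gamma_v^{-1}\gamma_u)'=\gamma_v^{-1}(u-v)\gamma_u,$$
the operator norm of $\gamma_u(s)-\gamma_v(s)$ is at most $\|u-v\|$.

For $\xi\in\mathfrak g$, define
$$\Psi_\xi(u)=u+\gamma_u\,\xi\,\gamma_u^{-1}.$$
Differentiation shows that the solution belonging to $\Psi_\xi(u)$ is $\gamma_u(s)\exp(s\xi)$. Therefore $\Psi_{-\xi}$ is the inverse of $\Psi_\xi$, and
$$G(\Psi_\xi(u))=G(u)\exp\xi. \tag{1}$$
Orthogonal conjugation preserves the Hilbert–Schmidt norm, so
$$\|\Psi_\xi(u)-\Psi_\eta(v)\|\le(1+2\|\xi\|)\,\|u-v\|+\|\xi-\eta\|. \tag{2}$$

**Exchange Lemma.** *There are a $1$-Lipschitz map $\sigma:U\to S$, a constant $L\ge1$, and bijections $\rho_t$ of $S\times U$, for $0\le t\le1$, such that*

*(i) $\rho_0$ is the identity, and the first component of $\rho_1(c,u)$ is $\sigma(u)$;*

*(ii) $\rho_t(c,u)$ and $\rho_t^{-1}(c,u)$ are $L$-Lipschitz in $(t,c,u)$.*

*Proof.* For unit vectors $p,p'$ at an angle $\theta\le\pi/3$, put
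$$\xi(p,p')=\frac{\theta}{\sin\theta}\,\bigl(\langle p,\cdot\rangle p'-\langle p',\cdot\rangle p\bigr),$$
with $\xi(p,p)=0$. This is a bounded Lipschitz function with values in $\mathfrak g$, and $\exp\xi(p,p')$ rotates $p$ to $p'$.

Fix an integer $m$ larger than the Lipschitz constant of $\kappa$. Given $p$ and $t$, set $p_i=\kappa(p,it/m)$ and $\xi_i=\xi(p_{i-1},p_i)$. Define
$$Z_t(p,u)=\bigl(p,\ \Psi_{\xi_1}\circ\cdots\circ\Psi_{\xi_m}(u)\bigr).$$
Its inverse applies the $\Psi_{-\xi_i}$ in the opposite order. By (2), both are Lipschitz in $(t,p,u)$.

The map $J(p,u)=(G(u)p,u)$ is an equivalence of $S\times U$. We set $\rho_t=J\circ Z_t\circ J^{-1}$, which satisfies (ii) and is the identity for $t=0$. Writing $p=G(u)^{-1}c$ and using (1), the first component of $\rho_t(c,u)$ is
$$G(u)\exp\xi_m\cdots\exp\xi_1\,p=G(u)\,\kappa(p,t).$$
Hence (i) holds with $\sigma(u)=G(u)e$. ∎

Note that $\rho_t$ and its inverse move every point by at most $L$.

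**The cascade.** We now apply the exchange on all scales below a given radius.

**Absorption Theorem.** *There is an equivalence $T:H\times[0,\infty)\to H\times H$ such that $T(x,0)=(x,0)$ and the second component of $T(x,a)$ has norm $a$.*

*Proof.* Identify the first factor with $\ell_2(\mathbb Z,U)$ and set $q=2L$. Given $a>0$, choose $k$ with $q^k\le a\le q^{k+1}$. Put $t_j=1$ for $j<k$, and
$$t_k=\frac{a-q^k}{q^{k+1}-q^k}.$$
Given $x=(x_j)$, write $u_j=q^{-j}x_j$, and put $c_j=\sigma(u_{j-1})$ for $j\le k$. Define $y_j=x_j$ for $j>k$, and
$$(c_{j+1},\,q^{-j}y_j)=\rho_{t_j}(c_j,\,u_j)\qquad\text{for }j\le k. \tag{3}$$
For $j<k$, the first component agrees with the definition of $c_{j+1}$, by (i). For $j=k$, it defines $c_{k+1}$. We set
$$T(x,a)=(y,v),\qquad v=a\,c_{k+1}.$$
Since $\|y_j-x_j\|\le Lq^j$, the sequence $y$ is square summable and $\|y-x\|\le2La$. If $a$ is a power of $q$, the two choices of $k$ give the same result, again by (i).

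*Bijectivity.* Given $(y,v)$ with $\|v\|=a>0$, we know $c_{k+1}=v/a$. Equation (3) then determines $(c_j,u_j)$ for $j=k,k-1,\ldots$ in turn. The resulting $x$ is square summable, because $\|x_j-y_j\|\le Lq^j$. The relations $c_j=\sigma(u_{j-1})$ hold for $j\le k$ by (i). Thus $(y,v)$ has exactly one preimage.

*Fixed radius.* Consider two inputs with the same $a$, write $\Delta$ for the difference of corresponding quantities, and put $D_j=q^j\|\Delta c_j\|$. For $j\le k$ we have
$$D_j\le q\|\Delta x_{j-1}\|,\qquad \|\Delta y_j\|\le L(D_j+\|\Delta x_j\|).$$
Also $\|\Delta v\|\le qL(D_k+\|\Delta x_k\|)$. So $T(\cdot,a)$ is Lipschitz, with a constant independent of $a$.

In the other direction, inverting (3) gives
$$\max\{D_j,\|\Delta x_j\|\}\le\tfrac12D_{j+1}+L\|\Delta y_j\|\qquad\text{for }j\le k. \tag{4}$$
Let $D$ be the $\ell_2$-norm of $(D_j)_{j\le k}$, which is finite because $D_j\le2q^j$. By (4), we have $D\le\frac12(D+D_{k+1})+L\|\Delta y\|$. Since $D_{k+1}\le q\|\Delta v\|$, it follows that
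$$D\le q\|\Delta v\|+2L\|\Delta y\|.$$
By (4), the norm of $(\Delta x_j)_{j\le k}$ obeys the same bound. So the inverse of $T(\cdot,a)$ is also Lipschitz, with a constant independent of $a$.

*Varying radius.* As $a$ runs through $[q^k,q^{k+1}]$, only $y_k$ and $v$ change. Their speeds are at most $L$ and $1+2L$. Together with continuity at $a=0$, this shows that $T$ is Lipschitz. Finally, $|a-a'|$ is at most the distance between $T(x,a)$ and $T(x',a')$. That distance therefore bounds $\|T(x,a)-T(x',a)\|$, and hence $\|x-x'\|$, up to constant factors. ∎

**From spheres to balls.** The theorem says in particular that a closed half-space is equivalent to $H$. Hence $M\times[0,1]$ is a manifold whenever $M$ is.

It also gives $B\cong S$; compare [Ive10]. Indeed, $T$ fixes the origin, so it is bi-Lipschitz for the chordal metric
$$\frac{\|z-z'\|}{\sqrt{1+\|z\|^2}\,\sqrt{1+\|z'\|^2}}.$$
The completions of the half-space and of the whole space in this metric are a closed hemisphere and a sphere, and the hemisphere is equivalent to $B$.

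Let $g:B\to S$ be an equivalence and let $C=\{(s,v)\in\mathbb R\times H:\|v\|\le s\}$. The homogeneous extension $(s,v)\mapsto s\,g(v/s)$ is an equivalence from $C$ to $H$. Combining it with $T^{-1}$, we get an equivalence
$$\Phi:H\times C\to H\times[0,\infty),\qquad \Phi(y,s,v)=(x,s), \tag{5}$$
that preserves $s$ and has $x=y$ when $s=0$.

## 4 Proving the Classification

All manifolds in this section are bounded. We first show that every map can be replaced by an embedding with a collar, uniquely up to an equivalence of the target. This lets us add manifolds by gluing, and an infinite sum finishes the proof.

**Small moves.** Nearby maps differ by finitely many ambient moves that depend on a parameter.

**Pushing Lemma.** *For each manifold $M$ there are $\varepsilon,\delta>0$ and maps $P_1,\ldots,P_n:M\times\varepsilon B\to M$ such that*

*(i) $P_k(y,0)=y$, and $(y,w)\mapsto(P_k(y,w),w)$ is an equivalence;*

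*(ii) for any maps $f,f':R\to M$ at distance at most $\delta$, there are maps $\beta_k:R\to\varepsilon B$ for which the recursion $g_0=f$, $g_k=P_k(g_{k-1},\beta_k)$ ends with $g_n=f'$.*

*Proof.* Choose a map $\chi_k:M\to[0,1]$, with support deep in $W_k$, such that the support of $\lambda_k$ is deep in $\{\chi_k=1\}$. Set
$$P_k(y,w)=\varphi_k^{-1}\bigl(\varphi_k(y)+\chi_k(y)\,w\bigr)$$
on $W_k$, and $P_k(y,w)=y$ elsewhere. For small $\varepsilon$, this is, in the chart, the identity of $H$ plus a $\frac12$-Lipschitz map with support deep in $\varphi_k(W_k)$. This gives (i).

For (ii), take $\beta_k=\lambda_k(f')\cdot(\varphi_kf'-\varphi_kg_{k-1})$, understood to be zero where $\lambda_k(f')=0$. By induction, $g_k$ stays within a constant multiple of $\delta$ from $f'$. For small $\delta$, the map $\beta_k$ is therefore well defined, has values in $\varepsilon B$, and vanishes unless $\chi_k(g_{k-1})=1$. Each $r\in R$ has an index $k$ with $\lambda_k(f'(r))=1$. Then $g_k(r)=f'(r)$, and all later $\beta$'s vanish at $r$. ∎

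Scaling the $\beta_k$ shows that maps at distance at most $\delta$ are homotopic.

**Variable products.** For a map $a:M\to[0,1]$, put
$$M(a)=\{(y,v)\in M\times H:\|v\|\le a(y)\}.$$
Products with fibers of varying size were used by Anderson and Schori to prove the topological stability of manifolds [AnSc69].

**Product Lemma.** *There is an equivalence $M\to M(a)$ that sends $y$ to $(y,0)$ whenever $a(y)=0$, and whose first component is homotopic to the identity.*

*Proof.* We first work in $H$. For $b:H\to[0,\infty)$, define $F_b:H(b)\to H$ as the first component of $\Phi(y,b(y),v)$. Write $Y(x,s)$ for the first component of $\Phi^{-1}(x,s)$. The preimages of $x$ under $F_b$ correspond to the solutions of
$$s=b(Y(x,s)).$$
If the Lipschitz constant of $b$ is small enough, the right-hand side is a contraction in $s$. There is then a unique solution, and it is Lipschitz in $x$. So $F_b$ is an equivalence. Moreover, $\|F_b(y,v)-y\|$ is at most a constant times $b(y)$.

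For two such functions, $F_{b'}^{-1}\circ F_b$ is an equivalence from $H(b)$ to $H(b')$. It fixes every point $(y,v)$ with $b(y)=b'(y)$, since the two formulas agree there.

Now write $a=a_1+\cdots+a_n$, where $a_k=a\lambda_k/\sum_i\lambda_i$. For small $\eta>0$, put $b_k=\eta(a_1+\cdots+a_k)$, with $b_0=0$. Read $b_{k-1}$ and $a_k$ in the $k$-th chart. Extend the first to $H$ by the Extension Theorem, and the second by zero. The preceding paragraph gives an equivalence that is the identity off the support of $a_k$. It therefore defines an equivalence $M(b_{k-1})\to M(b_k)$.

Compose these, starting with $M=M(b_0)$, and rescale the fibers of $M(b_n)=M(\eta a)$ by $1/\eta$. Points with $a(y)=0$ stay fixed. The first component moves by at most a constant times $\eta$, so it is homotopic to the identity. ∎

Taking $a=1$ gives an equivalence $M\to M\times B$ homotopic to the inclusion. We can also apply the lemma to $M\times[0,1]$. Since the convex body $[0,1]\times B$ is equivalent to $B$, we get
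$$M\cong M\times B\cong M\times[0,1]\times B\cong M\times[0,1]. \tag{6}$$
All these equivalences commute up to homotopy with the projections to $M$.

**Collars.** An embedding $i:R\to P$ of manifolds is *collared* if there is an equivalence from $P$ to a union $(R\times[0,1])\cup_RP'$, glued along $R\times\{1\}$, that sends $i(r)$ to $(r,0)$. A collar can be shortened by moving part of it into $P'$.

The next lemma shows that submanifolds of infinite codimension are collared, just like boundaries. Its proof combines Klee's shearing trick [Kle55] with Connelly's proof of Brown's collaring theorem [Bro62, Con71]. For Lipschitz collars in finite dimensions, see [LuVa77].

**Collar Lemma.** *Let $j:R\to M$ be an embedding of manifolds and let $w$ be an interior point of $B$. Then $i(r)=(j(r),w)$ is a collared embedding in $P=M\times B$.*

*Proof.* There is a finite uniform cover of $R$ by domains $O$ of charts $\psi$ such that $j(O)$ is deep in the domain of a chart $\varphi$ of $M$. Near $i(O)$, use the coordinates $(\varphi(y),v-w)\in H\times H$. In them, $i(r)$ is $(g(r),0)$, where $g=\varphi\circ j$.

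Extend $\psi\circ g^{-1}$ and $g\circ\psi^{-1}$ to maps $\alpha,\alpha':H\to H$. The shear $(z,v)\mapsto(z,v+\alpha(z))$, followed by the shear $(z,v)\mapsto(z-\alpha'(v),v)$, takes $(g(r),0)$ to $(0,\psi(r))$. Exchanging the two factors and applying $T^{-1}$, we get an equivalence $H\times H\to H\times[0,\infty)$ that takes $(g(r),0)$ to $(\psi(r),0)$.

Let $D$ be deep in $O$. We have just given all points of $P$ within some fixed distance of $i(D)$ bi-Lipschitz coordinates $(r,t)\in O\times[0,\infty)$. Every pair with $r$ close to $D$ and $t$ small occurs. Since $i$ is an embedding, $i(R)$ meets this neighborhood exactly in the points with $t=0$, provided the distance is small.

Attach $R\times[-1,0]$ to $P$ by identifying $(r,0)$ with $i(r)$. The coordinates extend to negative $t$ and remain bi-Lipschitz, because the distance of $(r,t)$ from $i(R)$ is comparable to $|t|$. For a map $b:R\to[0,1]$, let $P[b]$ be the union of $P$ and the points $(r,t)$ with $-b(r)\le t\le0$.

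Suppose $a\ge0$ is a small map with support in $D$, and $b+a\le1$. Then
$$(r,t)\mapsto
\begin{cases}
(r,\ t-a(r))&\text{if }t\le0,\\
(r,\ 2t-a(r))&\text{if }0\le t\le a(r),\\
(r,\ t)&\text{if }t\ge a(r)
\end{cases}$$
moves only a deep subset of the coordinate neighborhood. It extends by the identity to an equivalence $P[b]\to P[b+a]$, which takes $(r,-b(r))$ to $(r,-b(r)-a(r))$.

A partition of unity writes a small constant $\eta>0$ as a finite sum of such maps $a$. The composite equivalence $P\to P[\eta]$ takes $i(r)$ to $(r,-\eta)$, as required. ∎

It follows that *every map $f:R\to M$ of manifolds is homotopic to a collared embedding.* Indeed, choose an embedding $\iota:R\to\frac12B$. The map $r\mapsto(f(r),\iota(r),w)$ is collared in $M\times B\times B$, which we identify with $M$ by the Product Lemma. Given two maps into $M$, different choices of $w$ put the two images at positive distance.

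**Unknotting.** The collared embedding is unique in the following sense. The topological model for this statement is the theorem of Anderson and McCharen [AnMc70].

**Unknotting Lemma.** *If $i_0,i_1:R\to M$ are homotopic collared embeddings, then there is an equivalence $h:M\to M$ with $h\circ i_0=i_1$.*

*Proof.* Let $i$ be either embedding. We first construct an equivalence $M\to M\times B$ that takes $i(r)$ to $(i(r),0)$.

Write $M=(R\times[0,1])\cup_RM'$. Let $a$ equal the coordinate $t$ on the collar and $1$ on $M'$. Then $M(a)$ is the union of $M'\times B$ and $R\times C_1$, where
$$C_1=\{(t,v):\|v\|\le t\le1\}.$$
Radial rescaling from $(\frac12,0)$ is an equivalence from $C_1$ to $[0,1]\times B$ that fixes $(0,0)$ and $\{1\}\times B$. It defines an equivalence $M(a)\to M\times B$, which we compose with the one from the Product Lemma.

Next, fix an embedding $\iota:R\to\frac12B$, and extend $\iota\circ i^{-1}$ to a map $\alpha:M\to\frac12B$. The formula
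$$(y,v)\mapsto\bigl(y,\ v+(1-\|v\|)\,\alpha(y)\bigr)$$
is an equivalence of $M\times B$, since it changes each fiber by a $\frac12$-Lipschitz map that vanishes on $S$. It takes $(i(r),0)$ to $(i(r),\iota(r))$. So it suffices to carry $(i_0,\iota)$ to $(i_1,\iota)$ by an equivalence of $M\times B$.

Subdividing the homotopy, we need only carry $(f,\iota)$ to $(f',\iota)$ for maps $f,f':R\to M$ at distance at most $\delta$. Take the $\beta_k$ from the Pushing Lemma, and extend $\beta_k\circ\iota^{-1}$ to $\tilde\beta_k:B\to\varepsilon B$. The equivalence
$$(y,v)\mapsto\bigl(P_k(y,\tilde\beta_k(v)),\,v\bigr)$$
carries $(g_{k-1},\iota)$ to $(g_k,\iota)$. We compose these for $k=1,\ldots,n$. ∎

**Sums.** Fix a manifold $A$. A *marked manifold* is a manifold together with a homotopy class of maps from $A$ into it. We write $P\approx Q$ if there is an equivalence that respects the markings. A marked manifold is *basic* if its marking is a homotopy equivalence.

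Let $R$ be basic and $P$ marked. There is exactly one homotopy class of maps $R\to P$ that respects the markings. It contains a collared embedding. Any two such embeddings differ by an equivalence of $P$, and that equivalence necessarily respects the marking. Gluing two marked manifolds along such embeddings therefore gives a *sum*,
$$P+_RQ=P\cup_RQ,$$
which is well defined up to $\approx$.

The sum is again a marked manifold. It is complete, and it is uniformly covered by $R\times(-1,1)$ and the two open sets obtained from $P$ and $Q$ by deleting the first half of each collar.

**Sum Lemma.** *For basic $R,R'$ and marked $P,Q,Q'$, we have*
$$R+_RQ\approx Q\qquad\text{and}\qquad(P+_RQ)+_{R'}Q'\approx P+_R(Q+_{R'}Q').$$

*Proof.* For the first relation, use (6) to replace the summand $R$ by $R\times[0,1]$, and glue along one end. This only lengthens the collar of $R$ in $Q$. For the second, embed $R$ and $R'$ in $Q$ at positive distance and shorten their collars. Each embedding stays collared after gluing along the other, and the two sides describe the same union. ∎

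**Main result.** A homotopy equivalence gives an invertible summand, and we cancel it with an infinite sum, as in Mazur's argument [Maz59]. Hilbert space has room to place all the summands side by side at the same size, so the distortion stays bounded.

**Classification Theorem.** *Every homotopy equivalence $f:A\to M$ between bounded manifolds is homotopic to an equivalence.*

*Proof.* Mark $A$ by the identity and $M$ by $f$. Both are basic, and the claim is that $A\approx M$. Put $N=A+_MA$. By the Sum Lemma,
$$M+_AN\approx(M+_AA)+_MA\approx M+_MA\approx A. \tag{7}$$

Let $\{e_j,e_j':j\in\mathbb Z\}$ be an orthonormal basis of $H$, and set $m_j=e_j/2$ and $n_j=e_j'/2$. For $j\ge1$, let $K_j$ be the closed $\frac1{10}$-neighborhood of the segment from $m_j$ to $n_j$. These convex bodies are congruent, lie in the interior of $B$, and have mutual distances at least $\frac3{10}$. None contains $0$ or $m_0$.

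Fix collared embeddings of $A$ in $M$ and in $N$ that respect the markings, and adjust the metrics of $M$ and $N$ to make them isometric. Let $V_j$ be $A\times K_j$ with a copy of $M$ attached along $A\times\{m_j\}$ and a copy of $N$ attached along $A\times\{n_j\}$. Both attaching sets are collared, by the Collar Lemma. Using (6), the Sum Lemma, and (7), we get
$$V_1\approx M+_AA+_AN\approx A\approx A\times K_1.$$

The manifold $A\times\partial K_1$ is basic, because $\partial K_1\cong S$ is contractible. It is collared in both $V_1$ and $A\times K_1$, by a short radial collar. The Unknotting Lemma thus lets us choose the equivalence $V_1\to A\times K_1$ to be the identity on $A\times\partial K_1$. By congruence, we get equivalences $h_j:V_j\to A\times K_j$ with the same property, and all have the same Lipschitz constants.

Let $X_1$ be $A\times B$ with copies of $M$ and $N$ attached along $A\times\{m_j\}$ and $A\times\{n_j\}$ for all $j\ge1$, using the gluing metric. The $h_j$, extended by the identity, form a bijection $h:X_1\to A\times B$.

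We check that $h$ is an equivalence. Join two points $(a,b)$ and $(a',b')$ of $A\times B$ by stepping to $(a',b)$ and then following the segment to $(a',b')$. The segment splits into finitely many pieces, each contained in one $A\times K_j$ or in the set on which $h$ is the identity. The distances of all the steps add up to at most twice the distance between the two points. For points in attached copies, we add a first or last step inside one $V_j$. On every step, $h$ and $h^{-1}$ obey a common Lipschitz bound, so both are Lipschitz.

Now obtain $X_0$ from $X_1$ by attaching one more copy of $M$, along $A\times\{m_0\}$. Since $h$ fixes this set,
$$X_0\approx(A\times B)+_AM\approx M.$$
On the other hand, the isometry of $H$ that sends each $e_j$ to $e_{j+1}$ and fixes each $e_j'$ induces an isometry from $X_0$ to $X_1$. Both this isometry and $h$ fix $A\times\{0\}$, which represents the markings. Hence
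$$M\approx X_0\approx X_1\approx A\times B\approx A,$$
as required. ∎

## 5 Applications

We first describe a source of manifolds, and use it to extend the theorem to unbounded spaces. We then turn to particular cases.

**Tubes.** A bounded closed set $X\subseteq H$ has a *uniform tube* if there are $r>0$ and orthogonal projections $N_x$, Lipschitz in $x\in X$ for the operator norm, such that $(x,w)\mapsto x+w$ embeds
$$\{(x,w)\in X\times H:\ N_xw=w,\ \|w\|<r\}$$
onto an open subset of $H$. The set $X$ may have finite or infinite dimension.

**Tube Lemma.** *If $X$ is non-empty and has a uniform tube, then $X\times B\cong X\times S$ is a manifold.*

*Proof.* For $v=(v_1,v_2,\ldots)\in\ell_2(\mathbb N,H)$, put $v_j'=(I-N_x)v_j+N_xv_{j+1}$. The assignment $v\mapsto(N_xv_1,v')$ is a linear isometry onto $N_xH\times\ell_2(\mathbb N,H)$. Both it and its adjoint are Lipschitz in $x$. Hence
$$(x,v)\mapsto(x+N_xv_1,\ v')$$
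embeds $X\times\{\|v\|<r\}$ onto an open subset of a Hilbert space. Scaling the two charts of $S$ into $\{\|v\|<r\}$ gives two charts that cover $X\times S$ uniformly. ∎

**Unbounded manifolds.** Write $M^\flat$ for $M$ with the truncated metric $\min\{d,1\}$.

**General Classification Theorem.** *Every homotopy equivalence between manifolds, bounded or not, is homotopic to an equivalence.*

*Proof.* We first show that $H^\flat$ is a manifold. The smooth function
$$\Gamma(x)=\exp(-\|x\|^2/2)\,\bigl(x^{\otimes n}/\sqrt{n!}\,\bigr)_{n\ge0}$$
satisfies $\langle\Gamma(x),\Gamma(y)\rangle=\exp(-\|x-y\|^2/2)$. It therefore embeds $H^\flat$ in the closed span of its image. Its derivative is isometric, and translations of $H$ extend to linear isometries of that span.

Let $N_x$ be the projection to the normal space at $\Gamma(x)$. By the inverse function theorem, the normal map $(x,w)\mapsto\Gamma(x)+w$ is an open embedding near $(0,0)$. By translation, the same holds near every $(x,0)$, with the same constants, and $N_x$ is Lipschitz. Since $\Gamma$ embeds $H^\flat$, the normal map is a global embedding on a sufficiently thin tube. The Tube Lemma now shows that $H^\flat\times S$ is a manifold. Finally, $T(\cdot,1)$ is an equivalence $H\to H\times S$, and it remains one after truncation. So $H^\flat$ is a manifold.

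Composing charts, we see that $M^\flat$ is a bounded manifold for every manifold $M$. Let $f:A\to M$ be a homotopy equivalence with homotopy inverse $g$. The Classification Theorem gives an equivalence $h:A^\flat\to M^\flat$ such that, in the truncated metrics, $h$ is homotopic to $f$ and $h^{-1}$ is homotopic to $g$.

Truncation does not change lengths of paths. Hence $h$ is at bounded distance from $f$ in the original metric. It is thus Lipschitz on pairs at large distance, and we already know that it is Lipschitz on pairs at small distance. The same argument applies to $h^{-1}$. ∎

Ordinary homotopy type does not suffice, even in the bounded case. The manifold $H^\flat$ is topologically contractible. It has no Lipschitz contraction, whose tracks would have bounded length, so it is not equivalent to $B$.

**Contractible manifolds.** The simplest case of the classification plays the role of the Poincaré conjecture in this category.

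**Ball Theorem.** *For a bounded manifold $M$, the following are equivalent: $M\cong B$; $M$ is Lipschitz contractible; $M$ is equivalent to a Lipschitz retract of $H$.*

*Proof.* The ball is a retract of $H$. A bounded retract of $H$ is contracted by applying the retraction to a straight-line contraction. A Lipschitz contractible manifold is homotopy equivalent to $B$, and hence equivalent to it. ∎

For example, every finite power of $S$ is equivalent to $B$.

**Open subsets.** Henderson embedded every separable Hilbert manifold as an open subset of $H$ [Hen70]. An equivalence cannot do this for a bounded manifold, since the image would also be closed. We come as close as completeness allows.

**Domain Theorem.** *Every bounded manifold is equivalent to the closure of an open subset of $H$.*

*Proof.* Embed $M$ in $\frac12B$. By the Collar Lemma, $M\times\{0\}$ is collared in $B\times B$. A short collar $M\times[0,1]$ lies in the interior of $B\times B$. Its dense subset $M\times[0,1)$ is open in $H\times H$, and $M\cong M\times[0,1]$ by (6). ∎

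**Finite-dimensional manifolds.** Let $X$ and $Y$ be closed smooth manifolds of finite, possibly different, dimensions. Embedded smoothly in a finite-dimensional subspace of $H$, they have uniform tubes. Continuous mappings and homotopies between them can be smoothed. The Tube Lemma and the Classification Theorem thus give the following.

**Product Theorem.** *The spaces $X\times B$ and $Y\times B$ are bi-Lipschitz equivalent if and only if $X$ and $Y$ have the same homotopy type in the ordinary sense.*

For instance, the lens spaces $L(7,1)$ and $L(7,2)$ have equivalent products with $B$. By Chapman's theorem on Whitehead torsion, their products with the Hilbert cube are not even homeomorphic [Cha74].

## 6 Discussion

For Hilbert manifolds with finite uniform atlases, bounded distortion detects the Lipschitz homotopy type and nothing else. Several questions lie just beyond the method.

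- We use finiteness of the atlas in the Pushing, Product, and Collar Lemmas, where we compose one equivalence per chart. Does the classification hold when there are infinitely many charts, all of the same size and distortion?
- Parallel transport and the Extension Theorem both depend on the inner product. In view of [Seq26], is there a similar classification of manifolds modeled on $c_0$ or $\ell_p$?
- Which singular spaces become manifolds after multiplication by $B$? Our arguments do not decide this for a triod, or for an arbitrary bounded closed convex subset of $H$.
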